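\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bS}{\mathbb S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\db}{\bar\partial_b}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The corona theorem]{Complete Nevanlinna-Pick kernels and the corona theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This note proves the corona theorem, with bounds, for the multiplier algebra of every unitarily invariant complete Nevanlinna-Pick kernel on the unit ball whose Taylor coefficients are doubling. The theorem of Costea, Sawyer and Wick for the standard Besov-Sobolev scale is a special case and receives a new proof.

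The doubling hypothesis cannot simply be dropped. For an unbounded kernel with log-convex coefficients, we find an explicit condition on the coefficients which is necessary and sufficient for the corona theorem on the disc, and for the one-function corona theorem in every dimension. It follows that the corona theorem fails for certain rotation invariant complete Nevanlinna-Pick spaces on the open disc which lie between the Dirichlet space and the Hardy space, as close to the latter as one wishes.
\end{abstract}

\maketitle

\section{Introduction}
We begin with the terminology and the background of the problem. The two main results are Theorem \ref{doubling} and Theorem \ref{characterization}.

\subsection{Unitarily invariant kernels}
Let $\bB_d$ be the open unit ball of $\bC^d$, let $\bD=\bB_1$, and let $\sigma$ be the normalized surface measure on $\bS=\partial\bB_d$. All our kernels have the form
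$$k(z,w)=\sum_{n=0}^\infty a_n\la z,w\ra^n \qquad (z,w\in\bB_d),$$
where $a_0=1$, $a_n>0$ and $\sum a_nt^n$ has radius of convergence $1$. The letter $k$ is used for the kernel with these coefficients in any dimension. We write $H_k$ for its Hilbert space, $\cM_k$ for the multiplier algebra of $H_k$, and $\|\cdot\|_k$, $\|\cdot\|_\cM$ for their norms. If $u^{(n)}$ is the homogeneous part of $u$ of degree $n$ and $\|\cdot\|_2$ is the norm of $L^2(\sigma)$, then
\begin{equation}\label{norm}
\|u\|_k^2=\sum_{n=0}^\infty\omega(n)\|u^{(n)}\|_2^2,\qquad \omega(n)=\frac1{a_n}\binom{n+d-1}{d-1}.
\end{equation}
The radial derivative is $Ru=\sum nu^{(n)}$. We put
$$A_n=a_0+\dots+a_n,\qquad \rho_n=a_n/a_{n+1}.$$
The kernel is unbounded exactly when $A_n\to\infty$.

\subsection{Complete Nevanlinna-Pick kernels}
Define $b_n$ by $1-1/k(z,w)=\sum_{n\ge1}b_n\la z,w\ra^n$. Then $k$ is an irreducible complete Nevanlinna-Pick kernel, or a \emph{CNP kernel} for short, if and only if every $b_n$ is non-negative, see \cite[Lemma 2.3]{H}.

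\begin{definition}
The kernel $k$ is called doubling if there is a $C$ such that $C^{-1}a_n\le a_m\le Ca_n$ whenever $n\le m\le2n$. It is called a Kaluza kernel if $(a_n)$ is log-convex, i.e., if $(\rho_n)$ is non-increasing.
\end{definition}

For a Kaluza kernel, $\rho_n$ decreases to $1$, and so $(a_n)$ is non-increasing. By Kaluza's lemma, such a kernel is CNP, see \cite[Chapter 7]{AM}. The Drury-Arveson kernel ($a_n=1$) and the Dirichlet kernel ($a_n=1/(n+1)$) belong to both classes.

\subsection{The corona problem}
Call $f=(f^1,\dots,f^r)$ an \emph{$(r,\delta)$-tuple} if $\|f^\alpha\|_\cM\le1$ for all $\alpha$ and the Euclidean norm $|f|$ is at least $\delta>0$ on $\bB_d$.

\begin{definition}
The kernel $k$ has the corona property on $\bB_d$ if for every $(r,\delta)$-tuple $f$ there are $g^\alpha\in\cM_k$ with $\sum f^\alpha g^\alpha=1$. It has the inversion property if this holds for $r=1$. Either property is called uniform if the norms $\|g^\alpha\|_\cM$ can be bounded in terms of $k,d,r$ and $\delta$ alone.
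\end{definition}

The corona property says that $\bB_d$ is dense in the maximal ideal space of $\cM_k$. For CNP kernels it can be tested on $H_k$, by the Toeplitz corona theorem of Ball, Trent and Vinnikov \cite{BTV}, see also \cite[Theorem 8.57]{AM}.

\begin{thm}\label{toeplitz}
Let $k$ be a CNP kernel and $f^1,\dots,f^r\in\cM_k$. Suppose that every $h$ in a dense subspace of $H_k$ can be written as $\sum f^\alpha v^\alpha$ with $\sum\|v^\alpha\|_k^2\le C^2\|h\|_k^2$. Then $\sum f^\alpha g^\alpha=1$ for some multipliers $g^\alpha$ of norm at most $C$.
\end{thm}

Which CNP kernels have the corona property? The Szeg\H{o} kernel has it by Carleson's theorem \cite{Car}. Further positive answers on the disc are due to Tolokonnikov \cite{Tol} for the Dirichlet space, to Kidane and Trent \cite{KT} for the standard weighted Dirichlet spaces and to Luo \cite{Luo} for superharmonic weights. On the ball, Costea, Sawyer and Wick \cite{CSW} proved it when $a_n$ is comparable to $(n+1)^{-s}$ with $0\le s\le1$. For general radially weighted Besov spaces the inversion property is known, see \cite{LMN} and \cite{APRSS}. In Section \ref{secdoubling} we obtain the full corona theorem for all doubling CNP kernels, without using any of these results.

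In the other direction, Aleman, Hartz, McCarthy and Richter \cite{AHMR} showed that a \emph{bounded} CNP kernel has the corona property exactly when $H_k$ is an algebra. From a weighted shift of Salas \cite{Sal} they obtained a bounded Kaluza kernel without the inversion property. Their argument rests on the continuity of all functions of $H_k$ on the closed ball and does not apply to unbounded kernels. Section \ref{seckaluza} settles the unbounded case on the disc. It also identifies the Kaluza kernels with the uniform inversion property, a property studied for Beurling-Sobolev algebras by El-Fallah, Nikolski and Zarrabi \cite{ENZ}.

Throughout, the constants hidden in $\lesssim$ and $\approx$ depend only on $k,d,r$ and $\delta$.

\section{Two properties of multipliers}

\subsection{Raising the dimension}
The positivity of the $b_n$ allows us to add dummy variables.

\begin{lemma}\label{raise}
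Let $k$ be a CNP kernel and $d<d'$. Restriction from $\bB_{d'}$ to $\bB_d$ does not increase the multiplier norm. If $f$ is a multiplier on $\bB_d$, then $(z,z')\mapsto f(z)$ is a multiplier on $\bB_{d'}$ of the same norm.
\end{lemma}

\begin{proof}
Recall that $\|f\|_\cM\le1$ if and only if $k(z,w)(1-f(z)\overline{f(w)})$ is a positive kernel. This gives the first claim. Let $\mathbf a(t)=\sum a_nt^n$, $x=\la z,w\ra$ and $y=\la z',w'\ra$. Then
$$\frac{\mathbf a(x+y)}{\mathbf a(x)}=1+\mathbf a(x+y)\sum_{n\ge1}b_n\big((x+y)^n-x^n\big)$$
is a positive kernel on $\bB_{d'}$. The second claim follows by the Schur product theorem.
\end{proof}

\subsection{Polynomial approximation}
If $\chi(x)=\int_{\mathbb R}\check\chi(\theta)e^{i\theta x}d\theta$ with $\check\chi\in L^1(\mathbb R)$, then
$$\chi(R/N)u=\sum_n\chi(n/N)u^{(n)}=\int_{\mathbb R}\check\chi(\theta)\,u(e^{i\theta/N}\cdot)\,d\theta .$$
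So $\chi(R/N)$ has norm at most $\|\check\chi\|_1$ on each of $H_k$, $\cM_k$ and $H^\infty$. In particular, dilations are contractions on these spaces, and $\|RF\|_\cM\lesssim N\|F\|_\cM$ for polynomials $F$ of degree at most $N$.

Given $\delta$, we fix $\varphi\in C_c^\infty(-1,1)$ which equals $1$ on some interval $[-\eta,\eta]$ and is within $\delta/2$ of $e^{-t|x|}$, for some $t>0$, in the norm $\|\check\chi\|_1$. To find it, recall that a function in the Fourier algebra which vanishes at $0$ is a limit of $C_c^\infty$ functions vanishing near $0$. Hence $e^{-|x|}$ is a limit of $C_c^\infty$ functions equal to $1$ near $0$, and it remains to rescale. Put
$$u_j=\varphi(R/2^j)u\quad(j\ge0),\qquad \Delta_0u=u_0=u(0),\qquad \Delta_ju=u_j-u_{j-1}.$$
For $j\ge1$, the polynomial $\Delta_ju$ involves only degrees between $\eta2^{j-1}$ and $2^j$. Hence $\sum\|\Delta_ju\|_k^2\lesssim\|u\|_k^2$. If $\|f\|_\infty\le1$, then $f_j$ is uniformly within $\delta/2$ of a dilation of $f$. Thus, for a single holomorphic function $f$,
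\begin{equation}\label{below}
\delta\le|f|\le1\text{ on }\bB_d\quad\Longrightarrow\quad|f_j|\ge\delta/2\text{ on }\overline{\bB}_d .
\end{equation}

The next lemma is a paraproduct estimate valid for all our kernels.

\begin{lemma}\label{para}
If $\|f\|_\cM\le1$ and $u\in H_k$, then $\sum_{j\ge1}\|u_j\Delta_jf\|_k^2\lesssim\|u\|_k^2$.
\end{lemma}

\begin{proof}
We have $\Delta_j=\chi(R/2^j)$ with $\chi(x)=\varphi(x)-\varphi(2x)$. Let $v$ be the Taylor polynomial of $u$ of degree $2^j$. Then $\Delta_j(fu)=\Delta_j(fv)$, and
$$\Delta_j(fv)-v\Delta_jf=\int\check\chi(\theta)f(e^{i\theta/2^j}\cdot)\big(v(e^{i\theta/2^j}\cdot)-v\big)\,d\theta$$
has norm $\lesssim2^{-j}\|Rv\|_k$. The same bound holds for $u_j-v$, and $\|\Delta_jf\|_\cM\lesssim1$. Therefore
$$\|u_j\Delta_jf\|_k^2\lesssim\|\Delta_j(fu)\|_k^2+4^{-j}\sum_{n\le2^j}n^2\|u^{(n)}\|_k^2 .$$
Now sum over $j$.
\end{proof}

\section{The corona theorem for doubling kernels}\label{secdoubling}
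We use the Koszul complex, as in H\"ormander \cite{Hor}, and work with the tangential operator $\db$, as in Andersson and Carlsson \cite{AC}. The last equation in the complex is the critical one. There we separate a term linear in the derivatives of $f$ from quadratic terms, an idea which goes back to Wolff's proof of Carleson's theorem, see \cite[Chapter VIII]{Gar}. The remaining estimates are simple because Lemma \ref{raise} lets us take the dimension large.

In this section $k$ is doubling and $r\ge2$. Choose $s\ge0$ with $(n/m)^s\lesssim a_m/a_n\lesssim(m/n)^s$ for $1\le n\le m$. \emph{Until Theorem \ref{doubling} we assume that $d\ge r+s+3$.} Then $\omega_j=\omega(2^j)$ satisfies
\begin{equation}\label{growth}
2^{(r+2)(j-i)}\lesssim\omega_j/\omega_i\lesssim2^{(d+s)(j-i)}\qquad(i\le j).
\end{equation}

\subsection{Adapted sequences}
Give $\bS$ the metric $\varrho(\zeta,\xi)=|1-\la\zeta,\xi\ra|^{1/2}$. A ball of radius $t\le2$ has measure $\approx t^{2d}$. By \cite{Chr}, there are successively finer partitions $\cP_0,\cP_1,\dots$ of $\bS$, up to null sets, such that each cell of $\cP_j$ has diameter $\lesssim2^{-j/2}$ and measure $\approx2^{-jd}$. A ball of radius $\lesssim2^{-j/2}$ meets boundedly many cells of $\cP_j$.

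A sequence $x=(x_j)_{j\ge0}$ of non-negative functions on $\bS$ is \emph{adapted} if $x_j$ is constant on each cell of $\cP_j$. Terms with negative index are taken to be zero. Put
$$\mu_x=\sum_j\omega_jx_j^2\,\sigma,\qquad\|x\|^2=\mu_x(\bS),\qquad\|x\|_*^2=\sup_{i\ge0,\ Q\in\cP_i}\frac{\mu_x(Q)}{\omega_i\sigma(Q)}.$$
Note that $x_j\le\|x\|_*$. By \eqref{growth}, the last supremum changes only by a bounded factor if the terms $j<i$ are left out of $\mu_x(Q)$.

\begin{lemma}\label{bilinear}
For adapted sequences $c,\gamma,x$ and any integer $\nu$,
$$\Big\|\sum_j\gamma_{j+\nu}x_j\Big\|_{L^2(\mu_c)}\lesssim(1+|\nu|)^{1/2}\|c\|_*\|\gamma\|_*\|x\| .$$
\end{lemma}

\begin{proof}
Assume $\|c\|_*=\|\gamma\|_*=1$. We prove the estimate for the larger measure $\mu=\mu_c+\mu_\gamma$, which satisfies $\mu(Q)\le2\omega_j\sigma(Q)$ for $Q\in\cP_j$. Let $y\ge0$ be a unit vector in $L^2(\mu)$, and let $y_i$ be its conditional expectation on $\cP_i$ with respect to $\mu$. In $\int\gamma_{j+\nu}x_jy\,d\mu$ we may replace $y$ by $y_i$ with $i=\max(j,j+\nu)$. Since $\sum\int x_j^2d\mu\le2\|x\|^2$, the Cauchy-Schwarz inequality gives
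$$\Big(\sum_j\int\gamma_{j+\nu}x_jy\,d\mu\Big)^2\le2\|x\|^2\sum_{i\ge0}\int\gamma_{i-\nu'}^2\,y_i^2\,d\mu,\qquad\nu'=\max(-\nu,0).$$
For $Q\in\cP_l$ we have
$$\sum_{i\ge l}\int_Q\gamma_{i-\nu'}^2\,d\mu\le\nu'\mu(Q)+2\sum_{i\ge l}\omega_i\int_Q\gamma_i^2\,d\sigma\le(\nu'+2)\mu(Q).$$
By the martingale Carleson embedding theorem, $\sum_i\int\gamma_{i-\nu'}^2y_i^2d\mu\le4(\nu'+2)$.
\end{proof}

Consider the potentials $I_pF(\zeta)=\int F(\xi)\varrho(\zeta,\xi)^{p-2d}d\sigma(\xi)$ of a function $F\ge0$. They obey the usual rule $I_1I_pF\lesssim I_{p+1}F$ for $1\le p\le r$.

\begin{lemma}\label{trace}
Let $c$ and $x$ be adapted, with $\|c\|_*\lesssim1$. Put $\mu^q=\sum_j2^{-jq}\omega_jc_j^2\,\sigma$ and
$$F_p=\sum_j2^{jp/2}x_j,\qquad G_p=\sum_{l,m}2^{p\max(l,m)/2}\,2^{-|l-m|/2}c_lx_m .$$
Then
\begin{enumerate}
\item $\|I_{p-q}F_p\|_{L^2(\mu^q)}\lesssim\|x\|$ for $1\le q<p\le r$,
\item $\|I_pG_p\|_{L^2(\mu^0)}\lesssim\|x\|$ for $1\le p\le r$.
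\end{enumerate}
\end{lemma}

\begin{proof}
For $Q\in\cP_i$, let $\tilde Q$ be the union of the cells of $\cP_i$ within distance $2^{(1-i)/2}$ of $Q$. Let $E_iF$ be the function which equals $(\sigma(Q)^{-1}\int_{\tilde Q}F^2d\sigma)^{1/2}$ on $Q$. For $t\ge0$, the sequence $x^{[t]}=(E_ix_{i+t})_i$ is adapted. By \eqref{growth} and the bounded overlap of the sets $\tilde Q$,
\begin{equation}\label{shift}
\|x^{[t]}\|\lesssim2^{-t(r+2)/2}\|x\|,\qquad\|c^{[t]}\|_*\lesssim2^{-t(r+2)/2}.
\end{equation}
Let $B_i$ be the closed ball of radius $2^{(1-i)/2}$ about $\zeta$, so that $B_0=\bS$. The quadratic mean of $x_m$ on $B_i$ is $\lesssim E_ix_m(\zeta)$. If $i\ge m$, then even its supremum on $B_i$ is $\lesssim E_mx_m(\zeta)$. Split $\bS$ into $B_j$ and the sets $B_i\setminus B_{i+1}$ with $i<j$, and use the Cauchy-Schwarz inequality. This gives
\begin{equation}\label{pot}
I_px_j\lesssim\sum_{i\le j}2^{-ip/2}E_ix_j,\qquad I_p(c_lx_m)\lesssim\sum_{i\le j}2^{-ip/2}\,E_{\min(i,l)}c_l\;E_{\min(i,m)}x_m,
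\end{equation}
where $j=\max(l,m)$ in the second estimate.

(1) By \eqref{pot}, $I_{p-q}F_p\lesssim\sum_i2^{iq/2}x_i'$, where $x'=\sum_t2^{tp/2}x^{[t]}$. By \eqref{shift}, $\|x'\|\lesssim\|x\|$. Moreover,
$$2^{(i-j)q/2}\omega_j^{1/2}\|c_jx_i'\|_2\lesssim2^{-|i-j|/2}\omega_i^{1/2}\|x_i'\|_2 .$$
For $i\le j$ this follows from $\|c\|_*\lesssim1$ and $q\ge1$. For $i>j$ it follows from $c_j\lesssim1$ and \eqref{growth}. Sum over $i$ and take the $\ell^2$ norm in $j$.

(2) Insert \eqref{pot} into $I_pG_p$ and collect the terms with given $\nu=l-m$ and $t=j-i$. Their sum is at most
$$2^{tp/2}2^{-|\nu|/2}\sum_nc^{[t_1]}_{n+\nu_1}x^{[t_2]}_n,$$
where $t_1,t_2$ are the numbers $t$ and $\max(t-|\nu|,0)$ in some order, and $\nu_1=\nu-t_1+t_2$ satisfies $|\nu_1|\le|\nu|$. By Lemma \ref{bilinear} and \eqref{shift}, its norm in $L^2(\mu^0)$ is $\lesssim2^{-t}2^{-|\nu|/2}(1+|\nu|)^{1/2}\|x\|$. This is summable in $t$ and $\nu$.
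\end{proof}

\subsection{Majorants for a multiplier}
For a smooth function $u$ on $\bS$, write $\nabla u=(\db u,\db\bar u)$. Choose a point $\zeta_Q$ in each $Q\in\cP_j$. For a large fixed constant $C_0$, put
$$\Omega_Q=\{z\in\bC^d:|z-\zeta_Q|^2+|1-\la z,\zeta_Q\ra|\le C_02^{-j}\}.$$
This set is comparable to a polydisc with one radius $2^{-j}$ and $d-1$ complex tangential radii $2^{-j/2}$. For a holomorphic polynomial $u$, let $[u]_j$ be the function which equals $\sup_{\Omega_Q}|u|$ on $Q$. We write $[u]_j'$ when $C_0$ is replaced by a sufficiently larger constant.

The sets $\Omega_Q$, $Q\in\cP_j$, have bounded overlap and lie in a shell $\big||z|-1\big|\lesssim2^{-j}$. So the sub-mean value inequality and the maximum principle give
\begin{equation}\label{mean}
\|[u]_j'\|_2\lesssim\|u\|_2\quad\text{and}\quad[u]_j'\lesssim\|u\|_\infty\qquad\text{if }\deg u\le2^{j+1}.
\end{equation}
For each fixed $m$, Cauchy's estimates give
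\begin{gather}
|R^mu|+2^{-j/2}|\nabla R^mu|\lesssim2^{jm}[u]_j\quad\text{on }\bS,\label{cauchy}\\
\sup_{z,z'\in\Omega_Q}|u(z)-u(z')|\lesssim2^{(i-j)/2}[u]_i'\quad\text{on }Q\in\cP_j,\text{ for }i\le j.\label{osc}
\end{gather}

\begin{lemma}\label{major}
Let $f$ be an $(r,\delta)$-tuple and $h\in H_k$. Put $c_0=0$, $c_j=[\Delta_jf]_j$ for $j\ge1$, and $x_j=c_j[h_j]_j+[\Delta_jh]_j$ for $j\ge0$. Then
$$\|c\|_*\lesssim1,\qquad\|x\|\lesssim\|h\|_k,\qquad\|h\|_{L^2(\mu_c)}\lesssim\|h\|_k .$$
\end{lemma}

\begin{proof}
The polynomial $u_j\Delta_jf$ involves only degrees $\approx2^j$. Hence Lemma \ref{para}, \eqref{norm} and \eqref{mean} give
\begin{equation}\label{para2}
\sum_{j\ge1}\omega_j\|[u_j\Delta_jf]_j\|_2^2\lesssim\|u\|_k^2\qquad(u\in H_k).
\end{equation}
Let $P\in\cP_i$, let $N=\lfloor\epsilon2^i\rfloor$ and take $u=(N+1)^{-1}\sum_{n=N}^{2N}\la z,\zeta_P\ra^n$. If $\epsilon$ is a small enough constant, then for all $j\ge i$ we have $u_j=u$, and $|u|\ge1/2$ on $\Omega_Q$ for every $Q\in\cP_j$ inside $P$. Also, $\|u\|_k^2\approx2^{-i}/a_{2^i}\approx\omega_i\sigma(P)$. So \eqref{para2} yields $\sum_{j\ge i}\omega_j\int_Pc_j^2d\sigma\lesssim\omega_i\sigma(P)$, which proves $\|c\|_*\lesssim1$.

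Next, by \eqref{osc},
$$c_j[h_j]_j\lesssim[h_j\Delta_jf]_j+\sum_{i\le j}2^{(i-j)/2}c_j[\Delta_ih]_i' .$$
Since $\|c\|_*\lesssim1$, we have $\omega_j\|c_j[\Delta_ih]_i'\|_2^2\lesssim\omega_i\|[\Delta_ih]_i'\|_2^2\lesssim\|\Delta_ih\|_k^2$. Together with \eqref{para2}, this proves $\|x\|\lesssim\|h\|_k$.

Finally, $c_j|h|\lesssim x_j+|h-h_j|$ on $\bS$, and $\sum\omega_j\|h-h_j\|_2^2\lesssim\|h\|_k^2$ by \eqref{growth}.
\end{proof}

\subsection{Forms on the sphere}
The rotations $\zeta\mapsto e^{i\theta}\zeta$ split a tangential $(0,q)$-form $\psi$ into Fourier components $\psi^{(n)}$, $n\in\mathbb Z$. The operator $T\psi=\sum n\psi^{(n)}$ is a derivation which commutes with $\db$ and agrees with $R$ on holomorphic functions. Put
$$\|\psi\|_{(q)}^2=\sum_{n\in\mathbb Z}\frac{\omega(|n|)}{(1+|n|)^q}\|\psi^{(n)}\|_2^2 .$$
A smooth function $u$ on $\bS$ with $\db u=0$ extends holomorphically to the ball, and then $\|u\|_k=\|u\|_{(0)}$.

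We need the following classical facts about the canonical solution operator $K=\db^*\Box_b^{-1}$. See \cite{Fol} for the complex on the sphere, and \cite{FS}, \cite{Koe} for the estimates.

\begin{thm}\label{solver}
Let $1\le q\le d-2$. The operator $K$ takes smooth $(0,q)$-forms on $\bS$ to smooth $(0,q-1)$-forms and commutes with the unitary group. It satisfies $\db K\psi=\psi$ whenever $\db\psi=0$. Moreover, $|K\psi|\lesssim I_1|\psi|$, and $K$ is bounded from $L^2$ to the Sobolev space of order $1/2$.
\end{thm}

The last property gives $\|K\psi^{(n)}\|_2^2\lesssim(1+|n|)^{-1}\|\psi^{(n)}\|_2^2$. Hence
\begin{equation}\label{gain}
\|K\psi\|_{(q-1)}\lesssim\|\psi\|_{(q)} .
\end{equation}

\begin{lemma}\label{forms}
Let $0\le q\le r$ and fix an integer $M\ge d+s$.
\begin{enumerate}
\item If $\|\psi_j\|_2+2^{-jM}\|T^M\psi_j\|_2\lesssim2^{jq/2}\beta_j$ for $j\ge0$, then $\|\sum\psi_j\|_{(q)}^2\lesssim\sum\omega_j\beta_j^2$.
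\item Let $f$ and $c$ be as in Lemma \ref{major}, and $\mu^q$ as in Lemma \ref{trace}. For every smooth $(0,q)$-form $w$, we have $\|f^\alpha w\|_{(q)}\lesssim\|w\|_{(q)}+\|w\|_{L^2(\mu^q)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{growth}, the part of $\psi_j$ with $2^i\le1+|n|<2^{i+1}$ has $(q)$-norm at most a constant times
$$\omega_i^{1/2}2^{(j-i)q/2}\min(1,2^{(j-i)M})\beta_j\lesssim2^{-|i-j|/2}\omega_j^{1/2}\beta_j .$$
Sum over $j$ and take the $\ell^2$ norm in $i$.

(2) Let $\Pi_jw=\sum_{|n|\le2^j}w^{(n)}$. Then $f^\alpha w$ is the sum of $f^\alpha(0)\Pi_0w$ and the forms $f^\alpha_j\Pi_jw-f^\alpha_{j-1}\Pi_{j-1}w$, $j\ge1$. The $j$-th form has frequencies $|n|\le2^{j+1}$, and its $L^2$ norm is $\lesssim\|c_jw\|_2+\|w-\Pi_{j-1}w\|_2$. By \eqref{growth}, $\sum2^{-jq}\omega_j\|w-\Pi_{j-1}w\|_2^2\lesssim\|w\|_{(q)}^2$. Now apply (1).
\end{proof}

\subsection{Solving the Koszul complex}
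All the estimates are in place for the first main result.

\begin{thm}\label{doubling}
Every doubling CNP kernel has the uniform corona property on $\bB_d$, for every $d\ge1$.
\end{thm}

\begin{proof}
Let $f$ be an $(r,\delta)$-tuple. Appending a zero if necessary, assume $r\ge2$. By Lemma \ref{raise}, we may assume $d\ge r+s+3$. Dilations of $f$ are again $(r,\delta)$-tuples, and balls of $\cM_k$ are compact under pointwise convergence. So we may also assume that $f$ is holomorphic near $\overline{\bB}_d$. By Theorem \ref{toeplitz}, it is enough to solve $\sum f^\alpha v^\alpha=h$ with $\|v^\alpha\|_k\lesssim1$ for a polynomial $h$ with $\|h\|_k=1$. All series of forms below then converge in $C^\infty$. Let $c,x$ be as in Lemma \ref{major}, and let $\mu^q,F_p,G_p$ be as in Lemma \ref{trace}.

\smallskip
\emph{Step 1: The algebra.} Consider forms with values in the exterior algebra on $e_1,\dots,e_r$. Let $\iota$ be the antiderivation which vanishes on scalar forms and sends $e_\alpha$ to $f^\alpha$. It anticommutes with $\db$, and $\iota^2=0$. Put
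$$\phi=|f|^{-2}\sum\overline{f^\alpha}e_\alpha,\qquad\psi^q=h\,\phi\wedge(\db\phi)^q .$$
Since $\iota\phi=1$, we have $\iota\psi^0=h$ and $\iota\psi^{q+1}=\db\psi^q$. Also $\psi^r=0$. Starting from $w^{r-1}=0$, we choose successively, for $q=r-1,\dots,0$,
$$u^q=\psi^q+\iota w^q,\qquad\text{where }\db w^q=u^{q+1}\text{ and }u^r=0 .$$
This is possible by Theorem \ref{solver}, because $\db u^q=\iota\psi^{q+1}-\iota u^{q+1}=0$ at each stage. The components $v^\alpha$ of $u^0$ are then holomorphic, and $\sum f^\alpha v^\alpha=\iota u^0=h$. We must arrange that $\|u^0\|_{(0)}\lesssim1$.

\smallskip
\emph{Step 2: The data.} The components of $\psi^q$ are finite sums of forms
$$\Psi=h\,\Phi(f)\,\db\overline{f^{\alpha_1}}\wedge\dots\wedge\db\overline{f^{\alpha_q}},$$
where $\Phi\in C_c^\infty(\bC^r)$ depends only on $r$, $\delta$ and the indices. Let $\Psi_j$ be the same expression with $f_j,h_j$ in place of $f,h$, and let $\Psi_{-1}=0$. By \eqref{mean}, $[f_j]_j+[f_{j-1}]_j\lesssim1$. Each term in the Leibniz expansion of $T^m(\Psi_j-\Psi_{j-1})$ can be arranged to contain either a derivative of $\Delta_jh$, or a derivative of $h_j$ times a derivative of $\Delta_jf$ or its conjugate. So \eqref{cauchy} gives
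$$|T^m(\Psi_j-\Psi_{j-1})|\lesssim2^{jm}2^{jq/2}x_j\qquad(0\le m\le M).$$
By Lemma \ref{forms}(1) and Lemma \ref{major}, $\|\psi^q\|_{(q)}\lesssim1$. The same telescoping gives $|h||\nabla f|^q\lesssim F_q$. Since $|\nabla f|\lesssim\sum2^{l/2}c_l$, we conclude that
\begin{equation}\label{data}
|\psi^p|\lesssim F_p\quad\text{and}\quad|\psi^p|\lesssim|\nabla f|F_{p-1}\lesssim G_p\qquad(p\ge2).
\end{equation}

\smallskip
\emph{Step 3: Positive degrees.} For $1\le q\le r-2$, take $w^q=Ku^{q+1}$. By downward induction,
\begin{equation}\label{wq}
|w^q|\lesssim\sum_{q<p<r}I_{p-q}|\psi^p|\qquad(1\le q\le r-1).
\end{equation}
So $\|w^q\|_{L^2(\mu^q)}\lesssim1$ by \eqref{data} and Lemma \ref{trace}(1). Now \eqref{gain} and Lemma \ref{forms}(2) give $\|u^q\|_{(q)}\lesssim1+\|u^{q+1}\|_{(q+1)}$. Hence $\|u^1\|_{(1)}\lesssim1$.

\smallskip
\emph{Step 4: The linear term.} Write $\psi^1=\sum_\alpha Y^\alpha\,\db\overline{f^\alpha}$, where $Y^\alpha=h\,\Phi^\alpha(f)$ and $\Phi^\alpha$ is a $C_c^\infty$ function with values in $\Lambda^2\bC^r$. Put
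$$Y_j^\alpha=h_j\Phi^\alpha(f_j),\qquad Y_{-1}^\alpha=0,\qquad\lambda_j=\sum_\alpha Y_j^\alpha\,\overline{\Delta_jf^\alpha},\qquad\lambda=\sum_{j\ge1}\lambda_j .$$
By \eqref{cauchy}, $|T^m\lambda_j|+2^{-j/2}|\nabla T^m\lambda_j|\lesssim2^{jm}x_j$. So Lemma \ref{forms}(1) gives
\begin{equation}\label{lam1}
\|\lambda\|_{(0)}+\|\db\lambda\|_{(1)}+\|\db\bar\lambda\|_{(1)}\lesssim1 .
\end{equation}
Because $\Delta_lf$ is holomorphic, we have
$$\db\lambda-\psi^1=\sum_{l,\alpha}\Big((Y_l^\alpha-Y^\alpha)\,\db\overline{\Delta_lf^\alpha}+\overline{\Delta_lf^\alpha}\,\db Y_l^\alpha\Big),\qquad\db\bar\lambda=\sum_{l,\alpha}\Delta_lf^\alpha\,\db\overline{Y_l^\alpha}.$$
As in Step 2, $|Y^\alpha_m-Y^\alpha_{m-1}|+2^{-m/2}|\nabla(Y^\alpha_m-Y^\alpha_{m-1})|\lesssim x_m$. Therefore
\begin{equation}\label{lam2}
|\db\lambda-\psi^1|+|\db\bar\lambda|\lesssim\sum_lc_l\Big(2^{l/2}\sum_{m>l}x_m+\sum_{m\le l}2^{m/2}x_m\Big)=G_1 .
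\end{equation}
The components of $g=\bar\lambda-K\db\bar\lambda$ are holomorphic. By \eqref{gain} and \eqref{lam1}, they have norm $\lesssim1$ in $H_k$. By Lemma \ref{major}, they have norm $\lesssim1$ in $L^2(\mu^0)$ as well. Since $|\lambda|\lesssim|g|+I_1G_1$, Lemma \ref{trace}(2) shows that $\|\lambda\|_{L^2(\mu^0)}\lesssim1$.

\smallskip
\emph{Step 5: Degree zero.} Take $w^0=\lambda+K(u^1-\db\lambda)$. Then $\db w^0=u^1$, and $\|w^0\|_{(0)}\lesssim1$ by Step 3, \eqref{gain} and \eqref{lam1}. We have $u^1-\db\lambda=(\psi^1-\db\lambda)+\iota w^1$. So \eqref{data}, \eqref{wq} and \eqref{lam2} give
$$|w^0|\lesssim|\lambda|+\sum_{p=1}^{r-1}I_pG_p .$$
Hence $\|w^0\|_{L^2(\mu^0)}\lesssim1$, by Step 4 and Lemma \ref{trace}(2). A last application of Lemma \ref{forms}(2) gives $\|u^0\|_{(0)}\lesssim1$.
\end{proof}

\begin{corollary}
Every doubling kernel with non-increasing coefficients has the uniform corona property on $\bB_d$.
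\end{corollary}

\begin{proof}
With $s$ as above, put
$$a_n'=\lim_ma_m+\sum_{m\ge0}(a_m-a_{m+1})\Big(1+\frac n{m+1}\Big)^{-s-1}.$$
This sequence is log-convex, being a sum of log-convex sequences, and $a_0'=1$. The limit together with the terms $m\ge n$ is $\approx a_n$. The terms $m<n$, grouped dyadically, contribute $\lesssim a_n$. So $H_k$ has an equivalent norm whose kernel is doubling and CNP.
\end{proof}

\section{A characterization for Kaluza kernels}\label{seckaluza}
From now on, $k$ is a Kaluza kernel which need not be doubling. The aim of this section is to show that the following condition governs the corona problem for $k$.

\begin{definition}
A Kaluza kernel is called tight if $\kappa_L\to1$ as $L\to\infty$, where
$$\kappa_L=\sup_{n\ge1}\ \frac1{A_n}\sum_{j=0}^na_j\Big(\frac{a_{Ln}}{a_{Ln+1}}\Big)^j\qquad(L=1,2,\dots).$$
\end{definition}

The numbers $\kappa_L\in[1,\infty]$ do not increase with $L$. A doubling Kaluza kernel is tight, because $\rho_m\le e^{C/m}$. The kernel with $a_n=e^{-\sqrt n}$ is not doubling. It is tight, because $\rho_{Ln}^j\le e^{\sqrt{j/L}}$ for $j\le n$.

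\subsection{Sufficiency of tightness}
Let $H_{\ge N}$ be the space of all $u\in H_k$ with $u^{(n)}=0$ for $n<N$.

\begin{lemma}\label{local}
Let $k$ be tight, $\|f\|_\cM\le1$ and $|f|\ge\delta$ on $\bB_d$. Then $\|u/f_j\|_k\lesssim\|u\|_k$ for all $j\ge0$ and $u\in H_{\ge\eta2^{j-1}}$.
\end{lemma}

\begin{proof}
We first find an $L$, independent of $f$ and $j$, such that
\begin{equation}\label{far}
\|u/f_j\|_k\le4\delta^{-1}\|u\|_k\qquad(u\in H_{\ge L2^j}).
\end{equation}
Let $N=2^j$, let $L$ be even and put $\tau^2=\omega(LN+1)/\omega(LN)$. Then $1\le\tau^2\le\rho_{LN}e^{d/(LN)}$, and hence
$$\sum_{n\le2N}a_n(\tau^{2n}-1)\le\epsilon A_N,\qquad\text{where }\epsilon=2(e^{2d/L}\kappa_{L/2}-1).$$
Here we used $A_{2N}\le2A_N$. By tightness, $\epsilon\to0$ as $L\to\infty$.

Fix $\zeta\in\bS$. The slice $F(z)=f_j(z\zeta)$ is a multiplier on $\bD$ of norm at most $\|\check\varphi\|_1$. Let $p(z)=\sum_{n\le N}a_nz^n$, so that $\|p\|_k^2=p(1)=A_N$. The polynomial $Fp$ has degree at most $2N$. For $1\le t\le\tau$, the Cauchy-Schwarz inequality gives
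$$|F(t)p(t)-F(1)p(1)|\le\|Fp\|_k\Big(\sum_{n\le2N}a_n(t^n-1)^2\Big)^{1/2}\le\|\check\varphi\|_1\sqrt\epsilon\,A_N .$$
Also $p(t)\le(1+\epsilon)A_N$. In view of \eqref{below}, we get $|f_j|\ge\delta/4$ on $\tau\overline{\bB}_d$ once $L$ is large. Now consider the space of power series $\sum_{n\ge LN}y_nz^n$ with squared norm $\sum\omega(n)|y_n|^2$. Multiplication by $z$ has norm $\tau$ on it, since $\omega(n+1)/\omega(n)$ is non-increasing. By von Neumann's inequality, multiplication by $1/F$ has norm at most $4/\delta$. Apply this to the slice of $u$ and integrate over $\zeta$. By \eqref{norm}, this proves \eqref{far}.

Choose integers $B$ and $m$ with $L2^{-B}\le\eta/2$ and $m\eta2^{-B}\ge L$, and let $i=\max(j-B,0)$. Multiplication by $1/f_i$ has norm at most $4/\delta$ on $H_{\ge\eta2^{j-1}}$. This follows from \eqref{far} if $i>0$, and $f_0$ is a constant. So $E=1-f_j/f_i$ acts on that space with norm $\lesssim1$. It vanishes at the origin to order at least $\eta2^{j-B}$, whence $E^mu\in H_{\ge L2^j}$. The lemma now follows from \eqref{far} and the identity
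$$\frac u{f_j}=\frac1{f_i}\sum_{l<m}E^lu+\frac{E^mu}{f_j}. \qedhere$$
\end{proof}

\begin{proposition}\label{inversion}
A tight kernel has the uniform inversion property on $\bB_d$.
\end{proposition}

\begin{proof}
Let $f$ be as in Lemma \ref{local} and $u\in H_k$. Pointwise on the ball,
$$\frac uf=\frac{u(0)}{f(0)}+\sum_{j\ge1}y_j,\qquad y_j=\frac{v_j}{f_jf_{j-1}},\qquad v_j=f_j\Delta_ju-u_j\Delta_jf .$$
By Lemma \ref{para}, $\sum\|v_j\|_k^2\lesssim\|u\|_k^2$. The polynomial $v_j$ lies in $H_{\ge\eta2^{j-1}}$ and has degree at most $2^{j+1}$. Since $\|R(f_jf_{j-1})\|_\cM\lesssim2^j$, the quotient rule and Lemma \ref{local} give $\|Ry_j\|_k\lesssim2^j\|v_j\|_k$. Also $y_j^{(n)}=0$ unless $n\ge\eta2^{j-1}$. By the Cauchy-Schwarz inequality,
$$\Big\|\sum_jy_j^{(n)}\Big\|_k^2\le\Big(\sum_{\eta2^{j-1}\le n}\frac{4^j}{n^2}\Big)\sum_j\frac{n^2}{4^j}\|y_j^{(n)}\|_k^2\lesssim\sum_j4^{-j}\|(Ry_j)^{(n)}\|_k^2 .$$
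Summing over $n$, we get $\|u/f\|_k\lesssim\|u\|_k$.
\end{proof}

On the disc we can pass from one function to several. For $u\in L^2(\partial\bD)$, let $P_{>n}u$ be the part of its Fourier series with frequencies above $n$. Let $P_+$ be the Riesz projection and $P_-=I-P_+$. Put
$$\nu_n=\frac1{a_{n+1}}-\frac1{a_n},\qquad D(u)=\sum_{n\ge0}\nu_n\|P_{>n}u\|_2^2,\qquad\|u\|_W^2=\|u\|_2^2+D(u)+D(\bar u).$$
The space $W$ on which this norm is finite is $H_k+\overline{H_k}$, and $W\cap H^2=H_k$ isometrically. Since $P_{>n}(\bar gu)=P_{>n}(\bar gP_{>n}u)$ for $g\in H^\infty$, we have
\begin{equation}\label{coanalytic}
D(\bar gu)\le\|g\|_\infty^2D(u)\qquad(g\in H^\infty,\ u\in L^2).
\end{equation}
The next proof combines difference quotients, as in the local Dirichlet integral of \cite{RS}, with a case of Kacnelson's lemma, see \cite{AHMR2}.

\begin{lemma}\label{twosided}
Let $k$ be any Kaluza kernel on $\bD$ and $\|f\|_\cM\le1$. Then multiplication by $f$ and by $\bar f$ have norm $\lesssim1$ on $W$.
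\end{lemma}

\begin{proof}
For a power series $v$, put $\|v\|_\nu^2=\sum\nu_n|\hat v(n)|^2$. Since $\nu_n=(\rho_n-1)/a_n$,
$$\|v\|_\nu^2=\sum_m(\rho_m-\rho_{m+1})\Big\|\sum_{n\le m}v^{(n)}\Big\|_k^2 .$$
The weights $\rho_m-\rho_{m+1}$ are non-negative, and a Taylor polynomial of $fv$ depends only on the Taylor polynomial of $v$ of the same degree. Hence $\|fv\|_\nu\le\|v\|_\nu$.

For $u\in H_k$ and almost every $\zeta\in\partial\bD$, let $Q_\zeta u(z)=(u(\zeta)-u(z))/(\zeta-z)$. Its $n$-th Taylor coefficient has modulus $|P_{>n}u(\zeta)|$. So $D(u)=\int\|Q_\zeta u\|_\nu^2d\sigma$. From $u(\zeta)Q_\zeta f=Q_\zeta(fu)-fQ_\zeta u$ we get
$$\sum_n\nu_n\|uP_{>n}f\|_2^2=\int|u(\zeta)|^2\|Q_\zeta f\|_\nu^2\,d\sigma(\zeta)\le4\|u\|_k^2 .$$
As $P_{>n}(f\bar u)=P_{>n}(\bar uP_{>n}f)$, it follows that $D(f\bar u)\le4\|u\|_k^2$. With \eqref{coanalytic}, this shows that $f$ maps $\overline{H_k}$ boundedly into $W$. Thus $f$ multiplies $W$. So does $\bar f$, by conjugation.
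\end{proof}

\begin{proposition}\label{disc}
A tight kernel has the uniform corona property on $\bD$.
\end{proposition}

\begin{proof}
Let $f$ be an $(r,\delta)$-tuple, and let $O$ be the outer function with $|O|=|f|$ on the circle. Then $|O|\ge\delta$ and $|f^\alpha/O|\le1$ on $\bD$. For $u\in H_k$ we have $Ou=\sum\overline{(f^\alpha/O)}f^\alpha u$ on the circle. By \eqref{coanalytic}, $\|O\|_\cM\le r$. By Proposition \ref{inversion}, $\|1/O\|_\cM\lesssim1$.

Let $\|h\|_k=1$. By Lemma \ref{twosided}, the functions $\psi^\alpha=h\overline{f^\alpha}/(O\bar O)$ have norm $\lesssim1$ in $W$, and $\sum f^\alpha\psi^\alpha=h$. Carleson's theorem gives $G^\alpha\in H^\infty$ of norm $\lesssim1$ with $\sum f^\alpha G^\alpha=1$. Put
$$w^{\alpha\beta}=G^\alpha\psi^\beta-G^\beta\psi^\alpha,\qquad v^\beta=\psi^\beta-\sum_\alpha f^\alpha P_-w^{\alpha\beta}.$$
Applying \eqref{coanalytic} to the conjugates, we get $\|P_-w^{\alpha\beta}\|_W\lesssim1$. Hence $\|v^\beta\|_W\lesssim1$. Since $\sum_\alpha f^\alpha w^{\alpha\beta}=\psi^\beta-G^\beta h$, we also have $v^\beta=G^\beta h+\sum_\alpha f^\alpha P_+w^{\alpha\beta}\in H^2$. So $\|v^\beta\|_k\lesssim1$. By antisymmetry, $\sum f^\beta v^\beta=h$. Theorem \ref{toeplitz} finishes the proof.
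\end{proof}

\subsection{Necessity of tightness}
When $k$ is not tight, certain points outside the closed disc act almost like characters of $\cM_k$. The following lemma makes this precise.

\begin{lemma}\label{peak}
Let $d=1$ and suppose that $k$ is not tight. Then there is a $\theta\in(0,1)$, and for each $L$ there are a number $t_L\ge1$ and a polynomial $g_L$ of degree $n_L$, such that $t_L\to1$, $n_L\to\infty$ and
\begin{enumerate}
\item $g_L(t_L)=1$, $\|g_L\|_\infty\le\theta$ and $\|g_L\|_\cM\le4\sqrt e$,
\item $|P(t_L)|\le\sqrt2\,\|P\|_\cM$ for every polynomial $P$ of degree at most $Ln_L/2$,
\item $\|(1-z)g_L\|_\cM\to0$ if $k$ is unbounded.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a $\theta<1$ with $\kappa_L>\theta^{-2}$ for all $L$. So we can choose $n=n_L$ such that $\tilde A_n\ge\theta^{-2}A_n$, where
$$t=t_L=\rho_{Ln}^{1/2},\qquad\tilde a_j=a_jt^{2j},\qquad\tilde A_m=\tilde a_0+\dots+\tilde a_m .$$
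Clearly $t_L\to1$, and this forces $n_L\to\infty$. The numbers $\tilde a_0,\dots,\tilde a_{Ln}$ are non-increasing. Put
$$g=g_L=\tilde A_n^{-1}\sum_{j\le n}a_jt^jz^j .$$
Then $g(t)=1$, and $\|g\|_\infty=g(1)\le(A_n/\tilde A_n)^{1/2}\le\theta$ by the Cauchy-Schwarz inequality.

To bound the multiplier norm, note that $a_j'=\tilde a_{\min(j,n)}$ is log-convex. By Kaluza's lemma the associated coefficients $b_j'$ are non-negative, and $b_j'=b_jt^{2j}$ for $j\le n$. With $x=e^{-1/n}$, we have $\sum a_j'x^j\le\tilde A_n+n\tilde a_n\le2\tilde A_n$. Therefore
$$\sum_{j=1}^nb_jt^{2j}x^j\le\sum_{j\ge1}b_j'x^j\le1-\frac1{2\tilde A_n}.$$
The row $(\sqrt{b_j}M_z^j)_{j\ge1}$ is a contraction, see \cite[Lemma 5.2]{CH} and \cite[Section 4]{BJ}. Hence $q=\sum_{j=1}^nb_jt^jx^{j/2}z^j$ has multiplier norm at most $1-1/(4\tilde A_n)$, and $\|1/(1-q)\|_\cM\le4\tilde A_n$. The Taylor coefficients of $1/(1-q)$ are non-negative, and they equal $a_jt^jx^{j/2}$ for $j\le n$. A comparison of matrix entries shows that
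\begin{equation}\label{dom}
|\hat F(j)|\le\hat G(j)\text{ for all }j\quad\Longrightarrow\quad\|F\|_\cM\le\|G\|_\cM .
\end{equation}
Thus $\|g\|_\cM\le4\sqrt e$, and (1) is proved.

For (2), let $m=\deg P$ and $p=\sum_{j\le m}a_jt^jz^j$. Then $\|p\|_k^2=p(t)=\tilde A_m$ and $\tilde A_{2m}\le2\tilde A_m$. So
$$|P(t)|\tilde A_m\le\|Pp\|_k\tilde A_{2m}^{1/2}\le\sqrt2\,\|P\|_\cM\tilde A_m .$$

For (3), observe that all coefficients of $g$ are at most $1/\tilde A_n$, which tends to $0$. Fix $J$. The terms of $(1-z)g$ of degree at most $J$ therefore tend to $0$. So does the term of degree $n+1$, because $\|z^{n+1}\|_\cM^2=1/a_{n+1}$ makes its norm equal to $(\rho_n\tilde a_n)^{1/2}/\tilde A_n$. For $J<j\le n$, the $j$-th coefficient has modulus $(1-t/\rho_{j-1})\hat g(j-1)\le(\rho_J-1)\hat g(j-1)$. By \eqref{dom},
$$\limsup_L\|(1-z)g_L\|_\cM\le4\sqrt e\,\|z\|_\cM(\rho_J-1).$$
Let $J\to\infty$.
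\end{proof}

\begin{proposition}\label{failure}
A Kaluza kernel which is not tight fails the uniform inversion property on $\bD$. If it is also unbounded, then it fails the inversion property on $\bD$.
\end{proposition}

\begin{proof}
Let $\theta<\theta'<1$. The uniform inversion property would bound $\|(\lambda-g_L)^{-1}\|_\cM$ for $|\lambda|=\theta'$, independently of $L$. Cauchy's formula would then give $\|g_L^m\|_\cM\le C(\theta')^m$ for all $L$ and $m$. But $\|g_L^m\|_\cM\ge2^{-1/2}$ for $m\le L/2$, by Lemma \ref{peak}.

Now let $k$ be unbounded. We construct a multiplier whose spectral radius exceeds its supremum norm. Put $\gamma=1-\theta$, fix $m$ with $2\theta^m<\gamma/4$, and let $F_L=g_L^m(g_L-g_L(1))$. For some constant $C$,
$$F_L(1)=0,\quad F_L(t_L)\ge\gamma,\quad\|F_L\|_\infty\le2\theta^m,\quad\|F_L\|_\cM\le C,\quad\|(1-z)F_L\|_\cM\to0 .$$
Let $Y_L$ be multiplication by $F_L$. The operator $I-M_z$ is injective. So is its adjoint, because $\sum a_nz^n\notin H_k$. Thus both have dense range, and it follows that $Y_L\to0$ and $Y_L^*\to0$ strongly.

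\smallskip
\textbf{Claim}: If $P$ is a polynomial with $P(1)=0$, then
$$\limsup_L\|P+F_L\|_\cM\le\max(\|P\|_\cM,C),\qquad\limsup_L\|P+F_L\|_\infty\le\max(\|P\|_\infty,2\theta^m).$$

\textbf{Proof of the claim}: Let $X$ be multiplication by $P$. Then $\|XY_L\|\to0$, which gives the second inequality at once. The operator $X^*X-XX^*$ is compact, since $M_z$ is a weighted shift whose weights tend to $1$. Hence its products with $Y_L$, on either side, tend to $0$ in norm. It follows that $\|X^*Y_L\|\to0$ and $\|XY_L^*\|\to0$. So, modulo sequences tending to $0$ in norm, $(X+Y_L)^*(X+Y_L)$ is the sum of the positive elements $X^*X$ and $Y_L^*Y_L$, whose product is zero. The claim follows.

\smallskip
Starting from $S_0=0$, we choose $S_i=S_{i-1}+F_{L_i}$ and unit vectors $e_i\in H_k$ such that
\begin{enumerate}
\item[(a)] $\|S_i\|_\cM<C+1$ and $\|S_i\|_\infty<\gamma/4$,
\item[(b)] $\|F_{L_i}\|_k\le2^{-i}$, and $\|(S_i^l-S_{i-1}^l)e_l\|_k\le2^{-i-2}(\gamma/2)^l$ for $1\le l<i$,
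\item[(c)] $\|S_i^ie_i\|_k\ge\frac12(\gamma/2)^i$.
\end{enumerate}
Any sufficiently large $L_i$ will do. Indeed, (a) follows from the claim and (b) from the strong convergence. For (c), note that $S_{i-1}(t_L)\to0$. So for large $L_i$ we have $|S_i(t_{L_i})|\ge\gamma/2$ and $\deg S_i^i\le i(m+1)n_{L_i}\le L_in_{L_i}/2$, and Lemma \ref{peak}(2) applies.

The $S_i$ converge in $H_k$ to a multiplier $f$ with $\|f\|_\infty\le\gamma/4$. By (b) and (c), $\|f^le_l\|_k\ge\frac14(\gamma/2)^l$ for all $l$. Hence the spectrum of $f$ in $\cM_k$ contains a point $\lambda$ with $|\lambda|\ge\gamma/2$. The multiplier $\lambda-f$ is bounded below on $\bD$ and is not invertible.
\end{proof}

Putting the two directions together, we obtain the second main result.

\begin{thm}\label{characterization}
Let $k$ be a Kaluza kernel and $d\ge1$. The following are equivalent.
\begin{enumerate}
\item The kernel $k$ is tight.
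\item It has the uniform corona property on $\bD$.
\item It has the uniform inversion property on $\bB_d$.
\end{enumerate}
If $k$ is unbounded, then these are also equivalent to each of the following.
\begin{enumerate}
\item[(4)] It has the corona property on $\bD$.
\item[(5)] It has the inversion property on $\bB_d$.
\end{enumerate}
\end{thm}

\begin{proof}
By Propositions \ref{inversion} and \ref{disc}, (1) implies all the other statements. By Lemma \ref{raise}, each of (2) and (3) implies the uniform inversion property on $\bD$, and each of (4) and (5) implies the inversion property on $\bD$. Now apply Proposition \ref{failure}.
\end{proof}

\begin{corollary}
Let $(\epsilon_n)$ be any positive sequence tending to $0$. There is an unbounded Kaluza kernel with $\epsilon_n\le a_n\le1$ for all large $n$ which fails the inversion property, and hence the corona property, on every $\bB_d$.
\end{corollary}

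\begin{proof}
As in \cite{Sal}, we keep $\rho_j$ constant on long stretches. Let $N_0=0$. Given $a_j$ for $j\le N_{i-1}$, put $\alpha_i=a_{N_{i-1}}$ and choose an integer $n_i\ge1$ with $n_i\alpha_i\ge2N_{i-1}$. Set
$$N_i=in_i+1,\qquad\rho_j=e^{1/n_i}\quad(N_{i-1}\le j<N_i).$$
This defines a Kaluza kernel. We have $a_j\ge\alpha_i/e$ for $j\le n_i$, so $n_i\alpha_i/e\le A_{n_i}\le3n_i\alpha_i$. In particular, $k$ is unbounded. For $L\le i$, the terms with $j\ge n_i/2$ show that
$$\sum_{j\le n_i}a_j(\rho_{Ln_i}^j-1)\ge\frac{n_i\alpha_i}{4e}.$$
Hence $\kappa_L\ge1+1/(12e)$ for all $L$, and Theorem \ref{characterization} applies.

Finally, $a_j\ge e^{-(i+2)^2}$ for $j\le N_{i+1}$, whatever the choices made. So it suffices to take each $n_i$ so large that $\epsilon_j\le e^{-(i+2)^2}$ for $j\ge N_i$.
\end{proof}

With $\epsilon_n=1/(n+1)$, the space $H_k$ on the disc lies between the Dirichlet space and the Hardy space. With $\epsilon_n=1/\log(n+2)$, it contains every standard weighted Dirichlet space smaller than $H^2$.

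\section*{Epilogue}
Theorem \ref{characterization} and the result of \cite{AHMR} for bounded kernels together decide the corona problem for every Kaluza kernel on the disc. For an unbounded Kaluza kernel in dimension $d\ge2$, we have proved that doubling is sufficient for the corona property and that tightness is necessary. We have not decided the case of two or more functions when $d\ge2$ and the kernel is unbounded and tight but not doubling. Proposition \ref{inversion} shows that no single function can give a counterexample there.

\end{document}
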